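\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage{microtype}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf 1}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Unipotent Flows on Hyperbolic Cone-Manifolds]
{Unipotent Flows \\ on Hyperbolic Cone-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Horocycle flows, cone singularities, Mautner phenomenon,
twisted Cauchy--Riemann operators, mild mixing.}
\subjclass[2020]{37A25, 37A17, 37D40, 37C83, 57M50.}

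\begin{document}

\begin{abstract}
We prove that the horocycle flow of a closed hyperbolic surface with cone
points of arbitrary angles is ergodic and mildly mixing, and that the same
holds for unipotent flows on closed hyperbolic cone-manifolds of every
dimension. Representation theory, which is not available in this setting, is
replaced by an energy identity for twisted Cauchy--Riemann operators. We deduce
Moore's ergodicity theorem for cone surfaces, as well as unique ergodicity and
mixing of all orders for horocycle flows on branched covers of closed
hyperbolic surfaces.
\end{abstract}

\maketitle

\section{Introduction}

\noindent The ergodicity of the horocycle flow of a closed hyperbolic surface
goes back to G.~A.~Hedlund \cite{He}. It was later explained in terms of
unitary representations by F.~I.~Mautner \cite{Mau} and C.~C.~Moore \cite{Mo}:
on a finite volume quotient $\Gamma\backslash G$ of a simple Lie group, every
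unbounded one-parameter subgroup acts ergodically. The finer theory of
unipotent flows \cite{Fu}, \cite{Mar}, \cite{Ra}, \cite{Moz} also rests on the
action of $G$.

\noindent When the hyperbolic metric has cone singularities, the Lie algebra of
$G$ still acts by volume preserving vector fields, whose flows are defined
almost everywhere. In general, however, these flows do not generate an action
of $G$, and the holonomy is not discrete. Mautner's argument breaks down. It
compares two horocycle arcs of length $t\to\infty$ which separate to a fixed
distance, and the strip between them has area of order $t$, so that it cannot
be expected to avoid the singularities. For the geodesic flow one can turn to
the theory of hyperbolic systems with singularities \cite{Si}, \cite{LW}, but
that theory does not apply to parabolic flows. We know of no earlier ergodicity
theorem for unipotent flows on cone-manifolds outside the homogeneous case.

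\noindent The corresponding problem in zero curvature has a long history.
Translation flows are uniquely ergodic in almost all directions \cite{KMS},
although they can be minimal and non-ergodic already on branched double covers
of the torus \cite{Ve}. An approach by harmonic analysis, based on an isometry
property of the Cauchy--Riemann operators, was developed by G.~Forni
\cite{F97}, \cite{F20}, and extended to flat surfaces with non-rational
holonomy by Forni and N.~Moll \cite{FM}. Recently it has led to a proof of
ergodicity and weak mixing for billiards in irrational triangles
\cite{OA1}, \cite{OA2}.

\medskip
\noindent In this paper we solve the problem in constant negative curvature. By
a \emph{closed hyperbolic cone-manifold} of dimension $n\geq2$ we mean a space
$M$ obtained from finitely many compact geodesic simplices of $\Hy^n$ by gluing
their facets in pairs by isometries. Let $\Sigma\subset M$ be the image of the
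faces of dimension at most $n-2$. Then $M^*:=M\setminus\Sigma$ is an incomplete
hyperbolic manifold, which we assume connected and oriented. \emph{No condition
is imposed on the cone angles.} Examples are closed hyperbolic surfaces with
finitely many cone points, doubles of compact hyperbolic polyhedra, and the
branched covers of M.~Gromov and W.~Thurston \cite{GT}.

\noindent Let $P$ be the bundle of oriented orthonormal frames of $M^*$ and let
$\mu$ be its normalized Liouville measure. Every element $A$ of the Lie algebra
$\mathfrak g$ of $G:=SO_0(n,1)$ is a vector field on $P$, and it generates a
flow on $(P,\mu)$ (see \S\ref{sec:analysis}). This flow is called
\emph{unipotent} if $A\neq0$ is nilpotent. For $n=2$ the unipotent flows are
the horocycle flows. A flow $(\phi_t)$ is \emph{mildly mixing} if the constants
are the only functions $f\in L^2$ with
$\liminf_{t\to+\infty}\Vert f\circ\phi_t-f\Vert=0$. Mild mixing implies weak
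mixing.

\smallskip
\noindent Our main result is the following.

\begin{theorem}\label{thm:main}
On every closed hyperbolic cone-manifold, every unipotent flow is ergodic and
mildly mixing with respect to the Liouville measure.
\end{theorem}

\noindent For surfaces we obtain Moore's theorem in full.

\begin{theorem}\label{thm:moore}
On every closed hyperbolic cone surface, every $A\in\mathfrak g$ which generates
an unbounded subgroup of $G$ generates an ergodic flow on $(P,\mu)$.
Equivalently, the motion along curves of constant geodesic curvature $b$ is
ergodic for all $b\in[-1,1]$.
\end{theorem}

\noindent We say that $M$ is a \emph{branched cover} of a closed oriented
hyperbolic manifold $N$ if $M^*$ is a finite cover of the complement of the
$(n-2)$-skeleton of a geodesic triangulation of $N$, and $M$ is made of the
lifted simplices.

\begin{corollary}\label{cor:covers}
Let $M$ be a branched cover of a closed hyperbolic manifold $N$. Then every
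unipotent flow on $(P,\mu)$ is mixing of all orders. A forward orbit which
avoids $\Sigma$ is equidistributed in $P$ as soon as its projection is
equidistributed in the frame bundle of $N$. For $n=2$, every horocycle ray
which avoids $\Sigma$ is equidistributed, and the horocycle flow is uniquely
ergodic on the set of its complete orbits.
\end{corollary}

\noindent Thus the minimal non-ergodic covers of \cite{Ve} have no counterpart
for horocycle flows, wherever the branch points are placed.

\begin{remark}
Unique ergodicity fails for general cone surfaces. In the quotient of the upper
half-plane by $z\mapsto z+1$, the annulus between the geodesic loops based at
$i$ and at $3i$ contains closed horocycles, and its double is a closed cone
surface. We do not know whether unipotent flows are mixing for arbitrary cone
angles. For $n\geq3$, apart from unipotent flows, we treat only the geodesic
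frame flow.
\end{remark}

\noindent The heart of the proof is a Mautner phenomenon: a bounded function
invariant under the horocycle vector field $U$ is invariant under the
perpendicular geodesic vector field $Y$. We derive it from an identity for the
operators $U\pm iY$. These are Cauchy--Riemann operators twisted by the
generator of the rotations, and the identity is a counterpart of the one for a
scalar twist in \cite{F20}, \S3. The decomposition into angular modes is that
of V.~Guillemin and D.~Kazhdan \cite{GK}, used on flat cone surfaces in
\cite{FM}. Two devices for applying such an identity to a function which is
merely bounded are taken from \cite{OA1}: a cut-off near $\Sigma$ which bounds
the derivatives of each mode, and test functions supported on long orbit
segments that stay away from $\Sigma$.

\noindent Two steps of the flat argument fail in negative curvature. First, the
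spatial convolution of \cite{OA1} commutes both with the flow and with the
rotations. Here the horizontal convolution does not commute with $U$, while
smoothing along $Y$ preserves $U$-invariance but mixes the modes. We show that,
on invariant functions, the two agree in any prescribed mode if the kernels are
related by an Abel transform. Second, the energy form is indefinite, so its
vanishing does not force any derivative to vanish. It yields a recurrence over
all modes, which we close by a borderline inequality of Hardy type.

\medskip
\noindent Section~\ref{sec:analysis} sets up the local group action and the
flows. The energy identity is proved in Section~\ref{sec:CR} and the Mautner
phenomenon in Section~\ref{sec:mautner}. In Section~\ref{sec:geodesic} we give
a short proof, valid for all angles and dimensions, that the geodesic frame
flow is ergodic. The results stated above are derived in
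Section~\ref{sec:proofs}.

\section{Analysis on hyperbolic cone-manifolds}\label{sec:analysis}

\noindent We write $\Vert\cdot\Vert$ and $\ip{\cdot}{\cdot}$ for the norm and
the hermitian product of $L^2(P,\mu)$. Derivatives are taken in the sense of
distributions on the open manifold $P$, so that test functions vanish near
$\Sigma$.

\smallskip
\noindent For $p\in P$, let $d(p)$ be the minimum of $1$ and of the distance
from the base point of $p$ to $\Sigma$. The sets $\{d\geq\eps\}$ are compact,
and there is a constant $C>0$ such that
\begin{equation}\label{eq:volume}
\mu\{d\leq\eps\}\leq C\eps^2\,,\quad\text{for all }\eps>0\,.
\end{equation}
Indeed, the sum of the two smallest barycentric coordinates (in the hyperboloid
model) is a Lipschitz function on $M$ which vanishes on $\Sigma$, and its
sublevel sets satisfy this bound.

\smallskip
\noindent We identify $G$ with the bundle of oriented frames of $\Hy^n$. Let
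$o\in\Hy^n$ be the point fixed by $K:=SO(n)$, and let $|\gamma|$ be the
distance from $o$ to $\gamma o$. The group $K$ acts on $P$ on the right and
preserves $\mu$ and $d$. The exponential map at the base point of $p$ is a
local isometry from the hyperbolic ball of radius $d(p)$ into $M^*$. It defines
a frame $p\gamma\in P$ whenever $|\gamma|<d(p)$, and
$$
|d(p\gamma)-d(p)|\leq|\gamma|\,,\qquad
(p\gamma)\gamma'=p(\gamma\gamma')\quad\text{if }|\gamma|+|\gamma'|<d(p)\,.
$$
The map $p\mapsto p\gamma$ is a measure preserving diffeomorphism of
$\{d>|\gamma|\}$ onto its image. Each $A\in\mathfrak g$ is therefore a
divergence free vector field on $P$. We denote by $\phi^A_t$ its maximal local
flow, and by $|A|$ the constant speed at which it moves base points.

\begin{lemma}\label{lem:bad}
Let $E_A(T,\eps)$ be the set of frames whose orbit under $\phi^A$ meets
$\{d\leq\eps\}$ at some time in $[-T,T]$. There is a constant $C_A>0$ such that
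$$
\mu(E_A(T,\eps))\leq C_A\,\eps\,(T+\eps)\,,\quad\text{for all }T>0,\ 0<\eps<1\,.
$$
\end{lemma}

\begin{proof}
Such an orbit is defined and lies in $\{d\leq(1+|A|)\eps\}$ at one of the at
most $2T/\eps+1$ times of $\eps\Z\cap[-T,T]$. Each map $\phi^A_t$ is injective
and measure preserving on its domain, so the bound follows from
\eqref{eq:volume}.
\end{proof}

\noindent An orbit can cease to exist only by converging to $\Sigma$. By
Lemma~\ref{lem:bad} almost every orbit is complete, hence $\phi^A$ is a measure
preserving flow on $(P,\mu)$. It acts by a strongly continuous group of
isometries on $L^1$ and on $L^2$. A bounded function $f$ is invariant if and
only if $Af=0$, since this equation implies $f\circ\phi^A_t=f$ almost
everywhere on the domain of $\phi^A_t$.

\smallskip
\noindent Relations of $G$ hold in $P$ only as long as $\Sigma$ is avoided. We
need the following one. If $[A,Z]=Z$, then
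\begin{equation}\label{eq:commute}
\phi^A_s\,\phi^Z_t(p)=\phi^Z_{e^{-s}t}\,\phi^A_s(p)\,,
\end{equation}
provided that one of the following conditions holds:
\begin{enumerate}
\item[(a)] $d(\phi^Z_{t'}p)>|A|\,|s|$ for all $t'$ between $0$ and $t$;
\item[(b)] $d(\phi^A_{s'}p)>|Z|\,e^{-s'}|t|$ for all $s'$ between $0$ and $s$.
\end{enumerate}
In case (a) the curve $t'\mapsto\phi^A_s\phi^Z_{t'}(p)$ is defined and is an
integral curve of $e^{-s}Z$. In case (b) the curve
$s'\mapsto\phi^Z_{e^{-s'}t}\phi^A_{s'}(p)$ is defined and is an integral curve
of $A$.

\smallskip
\noindent Let $X_1,\dots,X_n\in\mathfrak g$ be the standard horizontal vector
fields, and let $V_{kl}$ be the vertical field which rotates the $k$-th vector
of the frame towards the $l$-th. We set $X:=X_1$, $Y:=X_2$, $V:=V_{12}$, so that
$$
[V,X]=Y\,,\qquad [V,Y]=-X\,,\qquad [X,Y]=-V\,.
$$
These fields generate a subgroup $H\simeq SO_0(2,1)$ of $G$. The horocycle
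fields
$$
U:=X+V\,,\qquad U^-:=X-V
$$
satisfy $[Y,U]=U$, $[Y,U^-]=-U^-$ and $|U|=|U^-|=|Y|=1$. We write
$h_t:=\phi^U_t$, $y_s:=\phi^Y_s$ and $r_\alpha:=\phi^V_\alpha$. Every non-zero
nilpotent element of $\mathfrak g$ is conjugate under $K$ to a real multiple of
$U$. Since $K$ acts on all of $P$, it suffices to study the flow $(h_t)$.

\section{The twisted Cauchy--Riemann operators}\label{sec:CR}

\noindent The circle action $(r_\alpha)$ decomposes a function, or a
distribution, into modes $u_k=\pi_ku$ with $Vu_k=iku_k$, $k\in\Z$. The
projections $\pi_k$ and $\Pi_j:=\sum_{k>j}\pi_k$ preserve $C^\infty_c(P)$ and
commute with multiplication by functions of $d$. Let
$$
\eta^\pm:=X\pm iY\,,\qquad \partial^\pm:=U\pm iY=\eta^\pm+V\,.
$$
Since $[V,\eta^\pm]=\mp i\eta^\pm$, the operator $\eta^+$ lowers the mode by
one and $\eta^-$ raises it by one. The formal adjoint of $\eta^\pm$ is
$-\eta^\mp$. For every distribution $u$,
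\begin{equation}\label{eq:modes}
\eta^+u_{j+1}=(\partial^+u)_j-ij\,u_j\,,\qquad
\eta^-u_j=(\partial^-u)_{j+1}-i(j+1)\,u_{j+1}\,.
\end{equation}
Let $\mathcal D$ be the space of compactly supported $u\in L^2(P)$ such that
$Uu$ and $Yu$ belong to $L^2(P)$. By \eqref{eq:modes} the form
$$
Q_j(w,u):=\ip{(\partial^+w)_j}{\eta^+u_{j+1}}
+\ip{(\partial^-w)_{j+1}}{\eta^-u_j}
$$
is well defined on $\mathcal D\times\mathcal D$.

\begin{proposition}\label{prop:energy}
For all $j\in\Z$ and all $w,u\in\mathcal D$,
\begin{equation}\label{eq:energy}
\frac i2\,Q_j(w,u)=\ip{\Pi_jYw}{Uu}-\ip{\Pi_jUw}{Yu+u}\,.
\end{equation}
\end{proposition}

\begin{proof}
By Friedrichs' lemma on mollifiers, $C_c^\infty(P)$ is dense in $\mathcal D$
for the norm $\Vert u\Vert+\Vert Uu\Vert+\Vert Yu\Vert$. Both sides of
\eqref{eq:energy} are continuous in this norm, so we may assume that $w$ and
$u$ are smooth. Write $\Pi=\Pi_j$. We have $[\eta^+,\Pi]=\eta^+\pi_{j+1}$,
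$[\eta^-,\Pi]=-\eta^-\pi_j$ and $[V,\Pi]=0$, hence
$$
[U,\Pi]=\frac12(\eta^+\pi_{j+1}-\eta^-\pi_j)\,,\qquad
[Y,\Pi]=\frac1{2i}(\eta^+\pi_{j+1}+\eta^-\pi_j)\,.
$$
Since $[U,Y]=-U$, it follows that
$$
U\Pi Y-Y\Pi U+\Pi U=[U,\Pi]Y-[Y,\Pi]U
=\frac i2\bigl(\eta^+\pi_{j+1}\partial^-+\eta^-\pi_j\partial^+\bigr)\,.
$$
We apply this identity to $w$, take the product with $u$ and integrate by
parts.
\end{proof}

\begin{corollary}\label{cor:apriori}
Let $u\in\mathcal D$ and assume that $Uu$ vanishes outside a set $E$ of the
form $\{d\leq c\}$ (the case $E=P$ is allowed). Then, for all $j\in\Z$,
$$
\Vert(\partial^+u)_j\Vert^2+\Vert(\partial^-u)_{j+1}\Vert^2
\leq 8\Vert Uu\Vert\bigl(\Vert\one_EYu\Vert+\Vert u\Vert\bigr)
+(|j|+1)^2\Vert u\Vert^2\,.
$$
\end{corollary}

\begin{proof}
Let $a^2$ denote the left hand side. By \eqref{eq:modes},
$$
a^2\leq|Q_j(u,u)|+(|j|+1)\,a\Vert u\Vert\,.
$$
Since $\Pi_j$ commutes with $\one_E$, formula \eqref{eq:energy} gives
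$|Q_j(u,u)|\leq4\Vert Uu\Vert(\Vert\one_EYu\Vert+\Vert u\Vert)$. The statement
follows.
\end{proof}

\section{The Mautner phenomenon}\label{sec:mautner}

\noindent The goal of this section is the following result.

\begin{theorem}\label{thm:mautner}
If $f\in L^\infty(P)$ and $Uf=0$, then $Yf=0$.
\end{theorem}

\noindent We may assume that $f$ is real and that $|f|\leq1$. Let
$\varphi:=Yf$. This distribution is again invariant, because
$U\varphi=YUf-Uf=0$. Throughout the section $\eps>0$ is small, and constants do
not depend on $\eps$, although they may depend on a fixed mode $j$. We set
$$
\omega=\omega(\eps):=\eps+\sup_{|s|\leq\eps}\Vert f\circ y_s-f\Vert\,.
$$
Then $\eps\leq\omega$, and $\omega\to0$ as $\eps\to0$.

\subsection{Regularity of the modes}

A family of complex valued kernels $\psi_\eps\in C^1_c(-\eps,\eps)$ is called
\emph{admissible} if
$$
|\psi_\eps|\leq C\eps^{-1}\,,\qquad|\psi_\eps'|\leq C\eps^{-2}\,,\qquad
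\int\psi_\eps=1+O(\eps)\,.
$$
Given such a family, let $S_\eps v:=\int\psi_\eps(s)\,v\circ y_s\,ds$. For
$v\in L^2(P)$ we have
\begin{equation}\label{eq:YS}
YS_\eps v=-\int\psi_\eps'(s)\,(v\circ y_s-v)\,ds\,.
\end{equation}
On the open set $\{d>\eps\}$ the function $S_\eps v$ makes sense, as a
distribution, for every distribution $v$ on $P$. There, by \eqref{eq:commute},
\begin{equation}\label{eq:US}
YS_\eps v=S_\eps Yv\,,\qquad
US_\eps v=\int\psi_\eps(s)\,e^{-s}\,(Uv)\circ y_s\,ds\,.
\end{equation}
Fix a smooth function $\chi$ equal to $0$ on $[0,2]$ and to $1$ on
$[3,\infty)$, and let
$$
w=w_\eps:=\chi(d/\eps)\,S_\eps f\,.
$$
By \eqref{eq:US}, $US_\eps f=0$ on $\{d>\eps\}$. Hence $w\in\mathcal D$, and
$Uw$ vanishes on $\{d>3\eps\}$. Both $Uw$ and $Yw$ are bounded pointwise by
$C/\eps$. From \eqref{eq:volume} and \eqref{eq:YS} we obtain
\begin{equation}\label{eq:w}
\Vert w-f\Vert\leq C\omega\,,\qquad
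\Vert Uw\Vert+\Vert\one_{\{d\leq3\eps\}}Yw\Vert\leq C\,,\qquad
\Vert Yw\Vert\leq C\omega/\eps\,.
\end{equation}

\begin{lemma}\label{lem:regular}
For every $j\in\Z$, the distributions $\varphi_j$, $Xf_j$ and $Yf_j$ belong to
$L^2(P)$, and
\begin{equation}\label{eq:etaf}
\eta^+f_{j+1}=i\varphi_j-ijf_j\,,\qquad
\eta^-f_j=-i\varphi_{j+1}-i(j+1)f_{j+1}\,.
\end{equation}
\end{lemma}

\begin{proof}
Since $\partial^\pm f=\pm i\varphi$, formulas \eqref{eq:etaf} are a special
case of \eqref{eq:modes}. Take any admissible family. By \eqref{eq:w} and
Corollary~\ref{cor:apriori} with $E=\{d\leq3\eps\}$, the functions
$(\partial^+w_\eps)_j$ are bounded in $L^2$. They converge to $i\varphi_j$ as
distributions, so $\varphi_j\in L^2$ for all $j$. By \eqref{eq:etaf} it follows
that $\eta^\pm f_j\in L^2$ for all $j$.
\end{proof}

\subsection{Kernels adapted to a mode}

The operator $S_\eps$ does not commute with the projections $\pi_k$. In spite
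of this, a suitable choice of the kernel turns the weak convergence in the
above proof into strong convergence.

\begin{lemma}\label{lem:abel}
For every $j\in\Z$ there is an admissible family such that, in $L^2(P)$, as
$\eps\to0$,
$$
\one_{\{d>3\eps\}}(\partial^+w_\eps)_j\to i\varphi_j\,,\qquad
\one_{\{d>3\eps\}}(\partial^-w_\eps)_{j+1}\to-i\varphi_{j+1}\,.
$$
\end{lemma}

\begin{proof}
For $z=(a,b)\in\R^2$, let $\gamma_z:=\exp(aX+bY)\in H$. Fix a smooth radial
probability density $\rho$ supported in $\{|z|<1/4\}$, let
$\rho_\eps(z):=\eps^{-2}\rho(z/\eps)$, and define on $\{d>\eps\}$
$$
T_\eps v(p):=\int\rho_\eps(z)\,v(p\gamma_z)\,dz\,.
$$
Since $\rho$ is radial, $T_\eps$ commutes with the rotations $r_\alpha$, hence
with $\pi_j$. The operators $\one_{\{d>3\eps\}}T_\eps$ are contractions of
$L^2$ and converge to the identity on $C_c(P)$, so they converge strongly to
the identity on $L^2$.

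\noindent In the Iwasawa decomposition
$\gamma_z=\exp(\alpha V)\exp(sY)\exp(tU)$ we have
$$
(\alpha,s,t)=(-a,b,a)+O(|z|^2)\,.
$$
In particular $z\mapsto(\alpha,s)$ is a diffeomorphism near the origin, and
$|s|+|t|<\eps$ on the support of $\rho_\eps$. Let $J(\alpha,s)$ be the absolute
value of the Jacobian of the inverse map, and define
$$
\psi_\eps(s):=\int e^{ij\alpha}\,\rho_\eps(z(\alpha,s))\,J(\alpha,s)\,d\alpha\,.
$$
This family is admissible. Let $v$ be a distribution with $Uv=0$. On
$\{d>\eps\}$ we have $v(p\gamma_z)=(v\circ y_s)(r_\alpha p)$, and the $j$-th
mode of the right hand side is $e^{ij\alpha}(v\circ y_s)_j$. Integration in $z$
gives
\begin{equation}\label{eq:abel}
T_\eps v_j=(T_\eps v)_j=(S_\eps v)_j\quad\text{on }\{d>\eps\}\,.
\end{equation}
We apply this formula to $v=\varphi$ and to $v=f$. On $\{d>3\eps\}$ we have
$w=S_\eps f$ and $Uw=0$, so that, by \eqref{eq:US} and \eqref{eq:modes},
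$$
(\partial^+w)_j=iT_\eps\varphi_j\,,\qquad
(\partial^-w)_{j+1}=\eta^-T_\eps f_j+i(j+1)w_{j+1}\,.
$$
The first limit follows, since $\varphi_j\in L^2$. For the second, the
derivative of $p\mapsto v(p\gamma)$ along $A$ equals
$((\Ad(\gamma^{-1})A)v)(p\gamma)$. The operator $\Ad(\gamma_z^{-1})$ preserves
the span of $X,Y,V$ and differs from the identity by $O(\eps)$. Hence
$$
\Vert\one_{\{d>3\eps\}}(\eta^-T_\eps f_j-T_\eps\eta^-f_j)\Vert
\leq C\eps\bigl(\Vert Xf_j\Vert+\Vert Yf_j\Vert+\Vert Vf_j\Vert\bigr)\,,
$$
which tends to zero by Lemma~\ref{lem:regular}. The second limit is therefore
$\eta^-f_j+i(j+1)f_{j+1}=-i\varphi_{j+1}$.
\end{proof}

\subsection{The recurrence}

We now construct test functions which are nearly invariant and vanish wherever
$w$ fails to be invariant.

\begin{lemma}\label{lem:test}
There are functions $u=u_\eps\in\mathcal D$, vanishing on $\{d<4\eps\}$, such
that
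$$
\Vert u-f\Vert\leq C\omega^{1/2}\,,\qquad
\Vert Uu\Vert\leq C\eps\,\omega^{-1/2}\,,\qquad
\Vert Yu\Vert\leq C\omega^{1/2}/\eps\,.
$$
\end{lemma}

\begin{proof}
Let $T:=\omega/\eps$. For $p$ with complete horocycle orbit, let
$$
\tau(p):=\inf\{|t|: d(h_tp)\leq5\eps\}\,,\qquad \zeta(p):=\min\{1,\tau(p)/T\}\,.
$$
By Lemma~\ref{lem:bad} the set $E:=E_U(2T,5\eps)$ has measure at most
$C\omega$. We have $\zeta=0$ on $\{d\leq5\eps\}$, $\zeta=1$ outside $E$, and
$$
|\zeta\circ h_t-\zeta|\leq\frac{|t|}T\,\one_E\,,\quad\text{for }|t|\leq T\,.
$$
Since $f$ is invariant, the function $v:=\zeta f$ satisfies
$$
\Vert v-f\Vert\leq C\omega^{1/2}\,,\qquad
\Vert Uv\Vert\leq C\omega^{1/2}/T=C\eps\,\omega^{-1/2}\,.
$$
In particular $\Vert v\circ y_s-v\Vert\leq C\omega^{1/2}$ for $|s|\leq\eps$.
Let $u:=S_\eps v$, for any admissible family. Then $u$ vanishes on
$\{d<4\eps\}$, so that \eqref{eq:US} holds on all of $P$. The three bounds
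follow from the above estimates, \eqref{eq:US} and \eqref{eq:YS}.
\end{proof}

\begin{proposition}\label{prop:recurrence}
For every $j\in\Z$,
\begin{equation}\label{eq:recurrence}
\Vert\varphi_j\Vert^2+\Vert\varphi_{j+1}\Vert^2
=j\ip{\varphi_j}{f_j}-(j+1)\ip{\varphi_{j+1}}{f_{j+1}}\,.
\end{equation}
\end{proposition}

\begin{proof}
Let $w$ be defined by the kernels of Lemma~\ref{lem:abel}, and let $u$ be given
by Lemma~\ref{lem:test}. The function $\Pi_jUw$ vanishes on $\{d>3\eps\}$,
while $Yu+u$ vanishes on $\{d<4\eps\}$. The last term of \eqref{eq:energy} is
therefore zero, and by \eqref{eq:w}
$$
|Q_j(w,u)|\leq2\Vert Yw\Vert\,\Vert Uu\Vert\leq C\omega^{1/2}\to0\,.
$$
On the other hand, $\Vert Uu\Vert\,\Vert Yu\Vert\leq C$ and
$\Vert Uu\Vert\leq C\eps^{1/2}$. By Corollary~\ref{cor:apriori} with $E=P$, and
by \eqref{eq:modes}, the functions $\eta^+u_{j+1}$ and $\eta^-u_j$ are bounded
in $L^2$. Since $u\to f$ in $L^2$, they converge weakly to $\eta^+f_{j+1}$ and
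$\eta^-f_j$. They vanish on $\{d\leq3\eps\}$, so Lemma~\ref{lem:abel} allows us
to pass to the limit in $Q_j(w,u)$:
$$
\ip{i\varphi_j}{\eta^+f_{j+1}}+\ip{-i\varphi_{j+1}}{\eta^-f_j}=0\,.
$$
By \eqref{eq:etaf}, this is \eqref{eq:recurrence}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mautner}]
Let $b_j:=-j\,\re\ip{\varphi_j}{f_j}$. Then $b_0=0$ and, by
\eqref{eq:recurrence},
$$
b_j-b_{j-1}=\Vert\varphi_{j-1}\Vert^2+\Vert\varphi_j\Vert^2\,.
$$
Hence $(b_j)$ is non-decreasing and, for $j\geq1$,
$$
b_j^2\leq j^2\Vert f_j\Vert^2\Vert\varphi_j\Vert^2
\leq j^2\Vert f_j\Vert^2(b_j-b_{j-1})\,.
$$
Suppose that $b_m>0$ for some $m\geq1$. For all $j>m$ we have
$(b_j-b_{j-1})/b_j^2\leq1/b_{j-1}-1/b_j$, so that
$$
\frac1j\leq\Vert f_j\Vert\Bigl(\frac1{b_{j-1}}-\frac1{b_j}\Bigr)^{1/2}
\leq\frac12\Bigl(\Vert f_j\Vert^2+\frac1{b_{j-1}}-\frac1{b_j}\Bigr)\,.
$$
The right hand side is summable because $f\in L^2$, and the left hand side is
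not. Thus $b_j=0$, hence $\varphi_j=0$, for all $j\geq0$. Since $f$ is real,
$\varphi_{-j}=\overline{\varphi_j}$, and we conclude that $\varphi=0$.
\end{proof}

\begin{remark}
Square summability of the modes is needed in the last step, and decay would not
suffice. For $0<c<1/2$, the relations \eqref{eq:recurrence} with $j\geq0$ are
satisfied by $\varphi_j=-cf_j$ and $\Vert f_j\Vert^2\asymp j^{2c-1}$, provided
that $(j+1-c)\Vert f_{j+1}\Vert^2=(j+c)\Vert f_j\Vert^2$. On smooth surfaces
this is the behavior of invariant distributions in the complementary series
(see \cite{FlaFo}).
\end{remark}

\section{The geodesic frame flow}\label{sec:geodesic}

\noindent In this section we show that bounded $Y$-invariant functions are
constant. The argument is a version of Hopf's, in which the structure theory of
functions of bounded variation takes the place of the local ergodic theorem
\cite{Si}, \cite{LW}. For $A\in\mathfrak g$, let $B(A)\subset P$ be the set of
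frames whose orbit under $\phi^A$ reaches $\Sigma$ in finite positive time.

\begin{lemma}\label{lem:bv}
Let $A,Z\in\mathfrak g$ satisfy $[A,Z]=Z\neq0$. If $f\in L^\infty(P)$ and
$Af=0$, then $Zf$ is a finite measure concentrated on $B(A)$.
\end{lemma}

\begin{proof}
Let $\delta(t):=\Vert f\circ\phi^Z_t-f\Vert_{L^1}$, for small $t\neq0$. Outside
the set $E_A(1,|Z||t|)$, condition (b) of \eqref{eq:commute} holds with $s=1$.
Since $f$ is invariant, almost everywhere outside this set we have
$$
f\circ\phi^Z_t-f=(f\circ\phi^Z_{t/e}-f)\circ\phi^A_1\,.
$$
By Lemma~\ref{lem:bad} it follows that $\delta(t)\leq\delta(t/e)+C|t|$. Since
$\delta(t)\to0$ as $t\to0$, iteration gives $\delta(t)\leq C'|t|$. Hence
$m:=Zf$ is a finite measure.

\noindent For $T>0$, let $O_T\subset P$ be the open domain of $\phi^A_T$. This
map is a volume preserving diffeomorphism of $O_T$ onto its image, which
preserves $f$ and sends $Z$ to $e^{-T}Z$. Therefore
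$|m|(O_T)\leq e^{-T}|m|(P)$. The complement of $B(A)$ is the intersection of
the sets $O_T$, so it has measure zero for $|m|$.
\end{proof}

\begin{proposition}\label{prop:geodesic}
Let $A=Y$, or let $n=2$ and $A=\Ad(\gamma)Y$ for some $\gamma\in G$. If
$f\in L^\infty(P)$ and $Af=0$, then $f$ is constant.
\end{proposition}

\begin{proof}
Assume first that $A=Y$. By Lemma~\ref{lem:bv}, $Uf$ and $U^-f$ are finite
measures, concentrated on $B(Y)$ and on $B(-Y)$ respectively. We claim that
they vanish.

\noindent The claim is local, so we identify a small open set $W\subset P$ with
an open subset of $G$, and extend this chart to the developing map of the
universal cover of $M^*$. Let $\mathcal L$ be the countable family of totally
geodesic $(n-2)$-planes of $\Hy^n$ spanned by faces of the developed simplices.
If a curve in $M^*$ converges to a point $x\in\Sigma$, it eventually crosses
only facets which contain $x$, hence its development converges to a point of a
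plane of $\mathcal L$. Thus the geodesic of $\Hy^n$ determined by a frame of
$W\cap B(Y)$ meets $\bigcup\mathcal L$ at a positive time. For a frame of
$W\cap B(-Y)$ it does so at a negative time.

\noindent Write the elements of $W$ as $\sigma g$, where $g\in H$ and $\sigma$
ranges over a local transversal to $H$ (a point, if $n=2$). On $H$ we use the
coordinates $(\xi^-,\xi^+,t)$, where $\xi^\pm\in\partial\Hy^2$ are the
endpoints of the geodesic $s\mapsto g\exp(sY)o$, and $Y=\partial_t$. We take
$W$ to be a box in the coordinates $(\sigma,\xi^-,\xi^+,t)$. Then
$f=F_\sigma(\xi^-,\xi^+)$, and $W\cap B(\pm Y)$ is the set of points with
$(\xi^-,\xi^+)\in\beta^\pm_\sigma$, for certain Borel sets $\beta^\pm_\sigma$.
Modulo $\partial_t$, the fields $U$ and $U^-$ are nowhere vanishing multiples
of $\partial_{\xi^-}$ and $\partial_{\xi^+}$. By the slicing theorem
(\cite{AFP}, Theorem 3.103), for almost every $\sigma$ the function $F_\sigma$
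has locally bounded variation, and
\begin{equation}\label{eq:carried}
\partial_{\xi^-}F_\sigma\text{ is concentrated on }\beta^+_\sigma\,,\qquad
\partial_{\xi^+}F_\sigma\text{ is concentrated on }\beta^-_\sigma\,.
\end{equation}

\noindent For almost every $\sigma$ the hyperbolic plane $\sigma Ho$ meets each
$L\in\mathcal L$ in at most one point, since the contrary is a proper analytic
condition on $\sigma H\in G/H$. For such $\sigma$ the set
$\Lambda:=\sigma Ho\cap\bigcup\mathcal L$ is countable. For $x\in\Lambda$, let
$\Gamma_x$ be the set of pairs $(\xi^-,\xi^+)$ whose geodesic passes through
$x$. It is the graph of a diffeomorphism of the circle, and
$$
\beta_\sigma^+\cup\beta_\sigma^-\subset\bigcup_{x\in\Lambda}\Gamma_x\,.
$$
A geodesic in $\beta^+_\sigma\cap\beta^-_\sigma$ passes through two distinct
points of $\Lambda$, hence this intersection is countable.

\noindent The restriction of the measure $\nabla F_\sigma$ to a smooth curve
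equals $\theta\nu\,d\mathcal H^1$, where $\theta$ is the jump of $F_\sigma$ and
$\nu$ is the unit normal (\cite{AFP}, Theorem 3.77). Along $\Gamma_x$ both
components of $\nu$ are non-zero. Consequently the two measures in
\eqref{eq:carried} have no atoms, and their total variations have the same null
sets. They are then both concentrated on the countable set
$\beta^+_\sigma\cap\beta^-_\sigma$, so they vanish. The claim is proved.

\noindent It follows that $X_1f=\frac12(U+U^-)f=0$. The same argument applies
with $(X_k,V_{k2})$ in place of $(X_1,V_{12})$, for every $k\neq2$. Thus
$X_kf=0$ for all $k$. These fields generate $\mathfrak g$ and $P$ is connected,
so $f$ is constant.

\smallskip
\noindent Now let $n=2$ and $A=\Ad(\gamma)Y$. We apply Lemma~\ref{lem:bv} to
the fields $\Ad(\gamma)U$ and $\Ad(\gamma)U^-$, and we assign to $g\in W$ the
coordinates $(\xi^-,\xi^+,t)$ of $g\gamma$. The orbits of $A$ project to curves
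at a fixed signed distance from the geodesics $(\xi^-,\xi^+)$. The set
$\Gamma_x$ of those which pass through a point $x$ is an orbit of the group of
rotations about $x$, so it is again the graph of a diffeomorphism. Two distinct
points lie on at most two such curves. The above proof therefore shows that $f$
is annihilated by $\Ad(\gamma)U$, $\Ad(\gamma)U^-$ and $A$, which span
$\mathfrak g$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\noindent The passage from ergodicity to mild mixing uses the shearing of
nearby horocycles, in the tradition of \cite{Mar} and \cite{Ra}. Here the
shear is available only on a set of positive measure, as for the special flows
of K.~Fr\k{a}czek and M.~Lema\'nczyk \cite{FL}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A bounded function invariant under $(h_t)$ is $Y$-invariant by
Theorem~\ref{thm:mautner}, hence constant by Proposition~\ref{prop:geodesic}.
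The flow is therefore ergodic.

\noindent Let $f\in L^2(P)$ and $t_k\to+\infty$ be such that
$f\circ h_{t_k}\to f$ in $L^2$. This property is inherited by the real and
imaginary parts of $f$ and by their truncations, so we may assume that $f$ is
real and bounded. It is also inherited by
$$
F:=\int_\R e^{-t^2}f\circ h_t\,dt\,,
$$
and the function $t\mapsto F(h_tp)$ is real analytic for almost every $p$.

\noindent Fix $\tau>0$ and define $s_k\in(0,\tau/t_k]$ by
$e^{-s_k}(t_k+\tau)=t_k$. By Lemma~\ref{lem:bad}, for large $k$ the set
$E_k:=E_U(t_k+\tau,s_k)$ has measure at most $C_0\tau$, where $C_0$ depends
only on $M$. By \eqref{eq:commute}, condition (a),
$$
F\circ y_{s_k}\circ h_{t_k+\tau}=F\circ h_{t_k}\circ y_{s_k}
\quad\text{outside }E_k\,.
$$
The flows preserve $\mu$, and $F\circ y_{s_k}\to F$ and $F\circ h_{t_k}\to F$
in $L^2$. Hence the left hand side converges in $L^2$ to $F\circ h_\tau$, and
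the right hand side converges to $F$. It follows that
$$
\mu\{F\circ h_\tau\neq F\}\leq C_0\tau\,.
$$
Let $\tau<1/C_0$. By ergodicity, for almost every $p$ the analytic function
$t\mapsto F(h_{t+\tau}p)-F(h_tp)$ vanishes on a set of positive measure, hence
identically. Thus $F\circ h_\tau=F$ for all small $\tau$, and $F$ is constant.
The Fourier transform of the Gaussian has no zeros, so by the spectral theorem
$f$ is constant as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moore}]
An element of $\mathfrak{so}(2,1)$ which generates an unbounded subgroup is
either nilpotent or a non-zero multiple of $\Ad(\gamma)Y$, for some
$\gamma\in G$. The two cases are covered by Theorem~\ref{thm:main} and
Proposition~\ref{prop:geodesic}. Up to rotations and scaling, these elements
are the fields $X+bV$ with $|b|\leq1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:covers}]
Let $P_N$ be the frame bundle of $N$, with Liouville measure $\mu_N$. The
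natural map $q:P\to P_N$ is a covering of finite degree $m$ onto an open set of
full measure, and it intertwines the unipotent flows. On $P_N$ the time-one map
is mixing of all orders \cite{Mar}, \cite{Moz}. The map $h_1$ is a finite,
hence isometric, extension of it, and it is weakly mixing by
Theorem~\ref{thm:main}. By a theorem of D.~Rudolph \cite{Ru}, a weakly mixing
isometric extension of a $k$-fold mixing transformation is $k$-fold mixing.
Thus $h_1$ is mixing of all orders. The same holds for the flow, since
$\{f\circ h_t:0\leq t\leq1\}$ is compact in $L^2$ for every bounded $f$.

\noindent Let $\nu_T$ be the uniform measure on the orbit segment
$\{h_tp:0\leq t\leq T\}$, and assume that $q_*\nu_T\to\mu_N$ as $T\to\infty$.
The function $d$ is the pull-back of a continuous function on $P_N$. Hence
$\limsup_T\nu_T\{d\leq\eps\}\leq C\eps^2$, and the family $(\nu_T)$ is tight on
$P$. Every limit $\nu$ is a probability measure with $q_*\nu=\mu_N$, so that
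$\nu\leq m\mu$. Moreover $\int U\psi\,d\nu=0$ for all $\psi\in C_c^\infty(P)$.
The density of $\nu$ is therefore a bounded solution of $Uf=0$, and $\nu=\mu$
by Theorem~\ref{thm:main}.

\noindent For $n=2$, every horocycle orbit is equidistributed in $P_N$ by
H.~Furstenberg's theorem \cite{Fu}. Hence every forward complete orbit is
equidistributed in $P$. By the ergodic theorem, $\mu$ is the only invariant
probability measure on the set of complete orbits.
\end{proof}

\end{document}
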